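\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Co}{\mathbf{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\de}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\fbox{\textit{#1}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Rigidity at complex cones for the abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
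We prove that an entire local minimizer of the self-dual $U(1)$-Yang--Mills--Higgs energy on $\C^k$, $k\ge3$, solves the first-order vortex equations and has algebraic zero set, as soon as one of its blow-downs is the cone over a smooth projective hypersurface of degree $d\ge k$. We also show that the blow-down of a minimizer is unique whenever one blow-down has a smooth link and multiplicity one, and we bound from below the Morse index of non-holomorphic solutions. The main ingredient is an exact identity, valid in every dimension, which compares the second variation with the square of a Dirac operator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the abelian Higgs model}
Given $u:\R^n\to\C$ and a connection $\nabla=d-i\alpha$, let $\omega:=d\alpha$ and $h:=\frac12(1-|u|^2)$. The self-dual abelian Higgs energy is the integral of
$$e:=|\nabla u|^2+|\omega|^2+h^2 .$$
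In this paper a \emph{solution} is a smooth entire critical point with
\begin{equation}\label{growth}
\int_{B_R}e\le\Lambda R^{n-2}\quad\text{for all }R>0 .
\end{equation}
By the work of Pigati--Stern \cite{PS}, as $R\to\infty$ the measures $\mu_R(A):=\frac{R^{2-n}}{2\pi}\int_{RA}e$ converge along subsequences to stationary integral cones of codimension two, called \emph{blow-downs}.

On $\R^{2k}=\C^k$ the energy has a large family of local minimizers, the \emph{vortices} \cite{Taubes,Bradlow}. They are the solutions of
\begin{equation}\label{vortex}
\nabla^{0,1}u=0,\qquad\omega^{0,2}=0,\qquad\sum_{l=1}^k\omega_{2l-1,2l}=h ,
\end{equation}
and their zero sets are complex hypersurfaces.

\subsection{Savin's theorem in codimension two}
Savin \cite{Savin} proved that an Allen--Cahn minimizer with a flat blow-down is one-dimensional. De Philippis--Halavati--Pigati \cite{DHP} obtained the counterpart for the abelian Higgs model: a minimizer whose blow-down is a plane of multiplicity one is two-dimensional, in every dimension. For finer regularity near such planes see \cite{NW}, and for minimizers near submanifolds with multiplicity see \cite{LO}.

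In codimension two, planes are only the simplest minimizing cones, since every complex cone is calibrated. The natural form of Savin's question is therefore: \emph{does a holomorphic blow-down force a minimizer to be holomorphic?}

For $n=4$ the answer is given by Badran \cite{Badran}, who showed that every stable solution is a vortex for some complex structure. This is a diffuse version of Micallef's theorem \cite{Micallef}; see also \cite{BGH,EFM}. Both proofs use test fields of bounded size and a logarithmic cut-off, so they need quadratic growth. To our knowledge, for $n>4$ no rigidity theorem was available at any non-flat cone.

\subsection{Main results}
A \emph{regular cone} $\Co\subset\R^n$ is the cone over a smooth closed embedded minimal submanifold $\Sigma^{n-3}\subset S^{n-1}$. When we say that $\Co$ is a blow-down, we mean that it has multiplicity one. The \emph{conjugate} of $(u,d-i\alpha)$ is $(\bar u,d+i\alpha)$.

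\begin{thm}\label{main}
Let $k\ge3$, and let $f$ be a homogeneous polynomial of degree $d\ge k$ on $\C^k$ with $df\ne0$ away from the origin. Let $(u,\nabla)$ be a local minimizer on $\C^k$ satisfying \eqref{growth}. If $\Co=\{f=0\}$ is one of its blow-downs, then $(u,\nabla)$ or its conjugate solves \eqref{vortex}. Moreover, $\{u=0\}$ is the zero set of a polynomial whose top-degree part is $f$.
\end{thm}

No rate of convergence is assumed, and nothing is assumed about the Jacobi fields of $\Co$. The theorem is the combination of two results.

\begin{definition}\label{asym}
A solution is \emph{asymptotic} to a regular cone $\Co$ if $\Co$ is its only blow-down and
$$|\nabla_\xi u|(x_j)+|\iota_\xi\omega|(x_j)\to0$$
whenever $|x_j|\to\infty$, $x_j/|x_j|\to p\in\Co$ and $\xi\in T_p\Co$.
\end{definition}

The first result extends the uniqueness of blow-downs in \cite{DHP} from planes to all regular cones, in the case of minimizers.

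\begin{thm}\label{unique}
Let $n\ge4$. A local minimizer satisfying \eqref{growth} which has a regular cone $\Co$ as a blow-down is asymptotic to $\Co$.
\end{thm}

The second one does not require minimality. In particular, it applies to stable solutions.

\begin{thm}\label{index}
Let $f$ be as in Theorem \ref{main}, and let $(u,\nabla)$ be a solution asymptotic to $\{f=0\}$. Then either the conclusions of Theorem \ref{main} hold, or the Morse index of $(u,\nabla)$ is at least $2^{-k}\binom dk$.
\end{thm}

The main point is Proposition \ref{identity}. It shows that the complex-linear part of the second variation, applied to the components of a spinor, is bounded by the square of a Dirac operator $\D$ minus an explicit nonnegative term. Hence a single harmonic spinor $\Psi$ with $\int_{B_R}|\Psi|^2=o(R^2)$ forces a stable solution to be holomorphic. In dimension $n>4$ such spinors must decay, and we find them by an index argument.

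The operator $\D$ is of the type introduced by Jackiw--Rossi \cite{JR} for fermions coupled to vortices. Averaging the second variation over multiplication by $i$ is the idea of \cite{Micallef,Badran}. Producing test fields from an index theorem goes back, for closed minimal surfaces, to Micallef--Wolfson \cite{MW}. Our weighted estimates follow the pattern of \cite{LM}, and Theorem \ref{unique} combines \cite{DHP} with the method of Simon \cite{Simon}.

\begin{rmk}
We do not classify all minimizers in any dimension $n>4$. Our arguments do not cover blow-downs with singular link or higher multiplicity, nor degrees $2\le d<k$.
\end{rmk}

\section{Preliminary estimates}

We write $m:=n-2$, $v:=\nabla u\in\C^n$, $Z:=\{|u|\le\frac34\}$ and $P:=-\Delta+|u|^2$. The dot $\xi\cdot\xi'=\sum\xi_j\xi'_j$ is complex \emph{bilinear}. Unlabelled norms are $L^2$ norms, and $H^1$ norms of charged fields are covariant.

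The following facts are in \cite{PS} and \cite[Sections 3--4]{DHP}. A solution satisfies
\begin{equation}\label{EL}
\nabla^*\nabla u=hu,\quad d^*\omega=\im(\bar uv),\quad Ph=|v|^2,\quad P\omega_{jl}=2\im(\bar v_jv_l),
\end{equation}
as well as $|u|\le1$ and $e\le Ce^{-K\dist(\cdot,Z)}$. The ratio $r^{-m}\int_{B_r(x)}e$ is nondecreasing in $r$. Translates of a solution subconverge smoothly up to gauge, and the rescalings of $Z$ converge to the support of the blow-down. The tensor $T:=e\,I-2\operatorname{Re}(v\otimes\bar v)-2\omega^*\omega$ is divergence-free.

The \emph{standard vortex} is the degree-one solution on $\R^2$ vanishing at $0$. It has energy $2\pi$ and satisfies $v_2=iv_1$, $\omega_{12}=h$ and $v_1(0)\neq0$. Up to translation, gauge and conjugation, it is the only nontrivial planar solution with energy at most $2\pi$ \cite{Taubes,JT}. We use the same name for its pullback to $\R^n$.

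\begin{lemma}\label{green}
The operator $P$ is invertible on $L^2$, and its inverse $G$ has a symmetric kernel $G(x,y)>0$. For some $\kappa>0$ and all $\varphi$ supported in $B_1(y)$,
\begin{equation}\label{Gdecay}
\|G\varphi\|_{H^1(B_1(x))}\le Ce^{-\kappa|x-y|}\|\varphi\| .
\end{equation}
If $w$ and $Pw$ are bounded, then $w=GPw$. In particular,
\begin{equation}\label{repr}
h=G|v|^2,\qquad\omega_{jl}=2G\im(\bar v_jv_l).
\end{equation}
\end{lemma}

\begin{proof}
By monotonicity, $|Z\cap B_L(x)|\le CL^{n-2}\le\frac12|B_L|$ for a fixed large $L$ and all $x$. The Poincar\'e inequality on these balls gives $P\ge c>0$. The kernel is positive by the maximum principle. Testing the equation for $G\varphi$ against $e^{2\kappa\min\{|x-y|,R\}}G\varphi$, with $\kappa$ small, gives \eqref{Gdecay}. This decay justifies $\int w\varphi=\int(Pw)G\varphi$ for $\varphi\in C_c^\infty$.
\end{proof}

By \eqref{repr}, for a solution the first equation in \eqref{vortex} implies the other two.

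\begin{lemma}\label{structure}
Let $(u,\nabla)$ be asymptotic to a regular cone $\Co$ with connected link. Then $\Co$ can be oriented so that the following hold.
\begin{enumerate}
\item[(i)] If $u(x_j)=0$, $|x_j|\to\infty$ and $x_j/|x_j|\to p$, the translates by $x_j$ converge smoothly, up to gauge, to the standard vortex on the oriented plane $(T_p\Co)^\perp$.
\item[(ii)] Outside a ball, $\{u=0\}$ is the graph over $\Co$ of a normal field $s$ with $|s|/|x|+|\nabla s|+|\nabla^2s|\to0$ at infinity. The set $Z$ lies at bounded distance from this graph.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x_j\in Z$ with $|x_j|\to\infty$ and $x_j/|x_j|\to p$, so that $p\in\Co$. A limit of the translates is nontrivial and invariant along $T_p\Co$. Monotonicity up to the radius $r|x_j|$, with $r\to0$, shows that its energy on a normal plane is at most $2\pi$. So it is a translate of the standard vortex or of its conjugate.

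Hence, near infinity, $Z$ is at bounded distance from $\{u=0\}$. The latter is a smooth submanifold whose tangent planes approach those of $\Co$, whose curvature tends to zero, and whose distinct sheets separate. Its projection to $\Co$ is then a covering near infinity. Each sheet carries energy $2\pi+o(1)$ per unit area, so there is exactly one sheet. The degree of $u$ around it gives the orientation.
\end{proof}

\section{The second variation and the Dirac operator}

\subsection{The Dirac operator}
Let $\Sp$ be the space of spinors, of dimension $2^{\lfloor n/2\rfloor}$, with Hermitian matrices $\gamma_j$ such that $\gamma_j\gamma_l+\gamma_l\gamma_j=2\delta_{jl}$. We set $\gamma(\xi):=\sum\xi_j\gamma_j$ for $\xi\in\C^n$, and $\gamma(\omega):=\sum_{j<l}\omega_{jl}\gamma_j\gamma_l$.

We consider pairs $\Psi=(\psi,\lambda)$ of $\Sp$-valued maps, where $\psi$ is differentiated with $\nabla$ and $\lambda$ with $d$. With $D:=\sum\gamma_j\nabla_j$, define
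$$\D\Psi:=(D\psi-u\lambda,\ \bar u\psi-D\lambda).$$
This operator is formally skew-adjoint, with principal part $\sum\Gamma_j\nabla_j$, where $\Gamma_j:=\operatorname{diag}(\gamma_j,-\gamma_j)$. Since $D^2\psi=-\nabla^*\nabla\psi-i\gamma(\omega)\psi$, for compactly supported $\Psi$ we have
\begin{equation}\label{weitz}
\|\D\Psi\|^2=\int|\nabla\Psi|^2+(V\Psi,\Psi),\qquad V:=\begin{pmatrix}|u|^2+i\gamma(\omega)&\gamma(v)\\ \gamma(\bar v)&|u|^2\end{pmatrix}.
\end{equation}

For $\chi\in\Sp$ let
$$\B\chi:=\big(\gamma(v)\chi,\ -(h+i\gamma(\omega))\chi\big).$$
By \eqref{EL} we have $D\gamma(v)=-(h+i\gamma(\omega))u$ and $D(h+i\gamma(\omega))=-\bar u\gamma(v)$. Thus $\D(\B\chi)=0$ for constant $\chi$. For a variable $\chi$ it follows that
\begin{equation}\label{lift}
\D(\B\chi)=\sum_j\Gamma_j\B\,\de_j\chi,\qquad\text{and}\qquad\Gamma_j\B+\B\gamma_j=2\big(v_j,\ i\gamma(\iota_{e_j}\omega)\big),
\end{equation}
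where the second formula comes from the Clifford relations.

\subsection{The main identity}
Along $(u+t\phi,\alpha+ta)$, the coefficient of $t^2$ in the energy is
$$\int|\nabla\phi-iau|^2-2\ang{\nabla u,ia\phi}+|da|^2+\ang{u,\phi}^2-h|\phi|^2 ,$$
where $\ang{z,z'}:=\operatorname{Re}(z\bar z')$. The \emph{Morse index} is the index of this form on compactly supported pairs $(\phi,a)$.

Adding $\int(\operatorname{div}a-\ang{iu,\phi})^2\ge0$ and integrating by parts, we get
$$\int|\nabla\phi|^2+(|u|^2-h)|\phi|^2+\sum_j\big(a_jPa_j+4a_j\im(\bar v_j\phi)\big).$$
Let $Q(\phi)$ be the minimum over $a\in H^1$, attained at $a_j=-2G\im(\bar v_j\phi)$. Then
$$Q_0(\phi):=\frac{Q(\phi)+Q(i\phi)}2=\int|\nabla\phi|^2+(|u|^2-h)|\phi|^2-2\sum_j(\bar v_j\phi,G(\bar v_j\phi))_{L^2}$$
is a Hermitian form.

\emph{The Morse index is at least the complex index of $Q_0$.} Indeed, let $Q_0<0$ on a complex subspace $W\subset C_c^\infty$. A real subspace $W'\subset W$ on which $Q\ge0$ has $W'\cap iW'=0$. Hence $Q$ has at least $\dim_\C W$ negative directions, and the corresponding one-forms $a$ can be approximated by compactly supported ones.

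For an $\Sp$-valued $\psi$, we let $Q_0(\psi)$ be the sum of $Q_0$ over its components. We also set
$$\Xi_\psi(x,y):=\gamma(v(y))\psi(x)+\gamma(v(x))\psi(y).$$

\begin{proposition}\label{identity}
For every solution and every $\psi\in C_c^\infty(\R^n,\Sp)$,
$$Q_0(\psi)+\frac12\iint G(x,y)|\Xi_\psi(x,y)|^2\,dx\,dy=\min_{\lambda\in H^1}\|\D(\psi,\lambda)\|^2 .$$
\end{proposition}

\begin{proof}
By \eqref{weitz}, the minimum is attained at $\lambda=-G(\gamma(\bar v)\psi)$. Subtracting $Q_0(\psi)$ from it leaves
$$((h+i\gamma(\omega))\psi,\psi)_{L^2}+2\sum_j(\bar v_j\psi,G(\bar v_j\psi))_{L^2}-(\gamma(\bar v)\psi,G(\gamma(\bar v)\psi))_{L^2}.$$
We have $\gamma(\bar v)\gamma(v)=|v|^2+2i\sum_{j<l}\im(\bar v_jv_l)\gamma_j\gamma_l$. So \eqref{repr} gives $h+i\gamma(\omega)=G(\gamma(v)^*\gamma(v))$, and the first term equals
$$\iint G(x,y)\,|\gamma(v(y))\psi(x)|^2 .$$
Since $2\bar v(x)\cdot v(y)-\gamma(v(y))\gamma(\bar v(x))=\gamma(v(x))^*\gamma(v(y))$, the other two terms add up to
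$$\iint G(x,y)\,\big(\gamma(v(y))\psi(x),\gamma(v(x))\psi(y)\big).$$
All integrals converge absolutely by \eqref{Gdecay}. We conclude by the symmetry of $G$.
\end{proof}

Let $\K$ be the space of solutions of $\D\Psi=0$ with $\int_{B_R}|\Psi|^2=o(R^2)$. Let $\K_0\subseteq\K$ consist of those with $\Xi_\psi\equiv0$. Unless $u\equiv0$, which \eqref{growth} excludes, an element of $\K$ with $\psi\equiv0$ vanishes: indeed $\lambda$ is then harmonic and $u\lambda=0$.

\begin{proposition}\label{alternative}
The Morse index is at least $\dim(\K/\K_0)/\dim\Sp$. If $\K_0\ne0$, then $v(x)\cdot v(y)=0$ for all $x,y\in\R^n$.
\end{proposition}

\begin{proof}
Let $\K'\subseteq\K$ be finite-dimensional, with $\K'\cap\K_0=0$. Let $\zeta_R$ be a standard cut-off between $B_R$ and $B_{2R}$. Uniformly on the unit sphere of $\K'$,
$$\|\D(\zeta_R\Psi)\|^2=\int|d\zeta_R|^2|\Psi|^2\to0,$$
while $\iint_{B_R\times B_R}G|\Xi_\psi|^2\ge c>0$ for large $R$. By Proposition \ref{identity}, $Q_0(\zeta_R\psi)<0$ for all nonzero $\Psi\in\K'$. On $\Sp$-valued maps $Q_0$ is a direct sum of $\dim\Sp$ copies of the scalar form, and the first claim follows.

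Now assume $\Xi_\psi\equiv0$ and $\psi(x_0)\neq0$. Taking $y=x$ gives $\gamma(v(x))\psi(x)=0$. If $\psi(x)\ne0$, this implies $v(x)\cdot v(x)=0$, and then
$$0=\gamma(v(x))\Xi_\psi(x,y)=2\,(v(x)\cdot v(y))\,\psi(x)\quad\text{for all }y.$$
If instead $\psi(x)=\psi(y)=0$, then $\Xi_\psi(x,x_0)=\Xi_\psi(y,x_0)=0$ says that $\gamma(v(x))$ and $\gamma(v(y))$ both annihilate $\psi(x_0)$. Hence so does their anticommutator $2v(x)\cdot v(y)$.
\end{proof}

\section{The model vortex}\label{s:model}

In Sections \ref{s:model}--\ref{s:transplant} we fix $f$ and $\Co$ as in Theorem \ref{main}, so that $n=2k$, and we let $\varrho:=\dist(\cdot,\Co)$. The link of $\Co$ is connected, since $k\ge3$.

We will use that \emph{the covectors $df(p)$, $p\in\Co$, span all $(1,0)$-covectors}. Otherwise some derivative $\de_\xi f$ would vanish on $\Co$, hence identically, as $f$ is square-free. Then $df(\xi)=0$ at the point $\xi\ne0$, a contradiction.

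\begin{lemma}\label{model}
There is a vortex with $u=e^{-\phi/2}f$, where $e^{-\phi/2}\le C\ang x^{1-d}$ and $\ang x:=(1+|x|^2)^{1/2}$. It satisfies $|\B|+|\nabla\B|\le Ce^{-K\varrho}$ and it is asymptotic to $\Co$.
\end{lemma}

\begin{proof}
With $\alpha^{0,1}:=\frac i2\bar\de\phi$, the system \eqref{vortex} reduces to $\Delta\phi=1-|f|^2e^{-\phi}$. We use the barrier of \cite{Badran}. Let
$$W:=\sum_{|I|\le d}\frac{(4d)^{|I|}}{I!}|\de^If|^2 .$$
Then $\Delta W\le W-|f|^2$, so $0\le\Delta\log W\le1-|f|^2/W$. Solve the equation on a large ball with boundary value $\log W$. The maximum principle gives $\log|f|^2\le\phi\le\log W$.

We have $W\ge c\ang x^{2d-2}$, $W-|f|^2\le C\ang x^{2d-2}$ and $|f|\ge c\varrho|x|^{d-1}$. Hence the nonnegative function $\log W-\phi$ is bounded on $\{\varrho\ge1\}$. Its Laplacian is bounded, so by Harnack's inequality it is bounded at distance at least $C$ from the boundary. In the limit we get an entire solution with $|\phi-\log W|\le C$.

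On $B_1(x)$, the functions $f/\sqrt{W(x)}$ and $\phi-\log W(x)$ are bounded, hence so are their derivatives. On $\{\varrho\ge1\}$, the function $w:=\log|u|^2\le0$ is bounded and solves $\Delta w=e^w-1$. So it decays exponentially in $\varrho$, together with its derivatives. This gives the bound on $\B$, and \eqref{growth}.

Finally, let $x_j\in\Co$ diverge, with $x_j/|x_j|\to p$. Along a subsequence, $f(x_j+\cdot)/\sqrt{W(x_j)}$ tends to a linear function $\ell$ with kernel $T_p\Co$. The limit of $\phi(x_j+\cdot)-\log W(x_j)$ solves the equation with $\ell$ in place of $f$, and differs from the potential of the standard vortex by a bounded function $w$. This satisfies $\Delta w=qw$ with $q$ bounded and $q\ge c\min\{1,|\ell|^2\}$, so $w=0$ as in Lemma \ref{green}. Together with the exponential decay, this shows that the solution is asymptotic to $\Co$.
\end{proof}

We realize $\Sp$ as $\Lambda^*\C^k$, in such a way that $(1,0)$-covectors act by contraction. Their common kernel is spanned by $\chi_0:=1$. Let $\Sp^\pm$ be the even and odd parts, and call $\Psi$ \emph{even} if $(\psi,\lambda)\in\Sp^+\times\Sp^-$ and \emph{odd} if $(\psi,\lambda)\in\Sp^-\times\Sp^+$. The operator $\D$ exchanges the two types.

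\begin{lemma}\label{modes}
For the model vortex, the following hold.
\begin{enumerate}
\item[(i)] There are $\binom dk$ independent even solutions of $\D\Psi=0$ such that $\int_{B_{2R}\setminus B_R}|\Psi|^2\le C$ for all $R$.
\item[(ii)] The space $\K$ contains no nonzero odd element.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $g$ be a polynomial of degree at most $d-k$. The section $\sigma:=e^{-\phi/2}g$ is holomorphic, and $|\sigma|\le C\ang x^{1-k}$. Set
$$w:=G(\bar u\sigma),\qquad\psi:=(\sigma-uw)\chi_0,\qquad\lambda:=-\gamma(dw)\chi_0 .$$
Since $\gamma(\nabla\sigma)\chi_0=\gamma(v)\chi_0=0$, we have $D\psi=u\lambda$. Also $D\lambda=-\Delta w\,\chi_0=\bar u\psi$. Thus $\D\Psi=0$, and \eqref{Gdecay} gives $\|\Psi\|_{L^2(B_1(x))}\le C\ang x^{1-k}$.

Fix $L$ such that $V\ge\frac12$ on $\{\varrho\ge L\}$. Let $\zeta$ be a cut-off adapted to the annulus $B_{2R}\setminus B_R$, multiplied by a cut-off vanishing on $\{\varrho\le L\}$ and equal to $1$ on $\{\varrho\ge L+1\}$. Applying \eqref{weitz} to $\zeta\Psi$, we obtain
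$$\int_{B_{2R}\setminus B_R}|\Psi|^2\le CR^{2-2k}\big(R^{m}+R^{-2}R^n\big)\le C .$$
On $\Co$ we have $\psi=\sigma\chi_0$, and $g|_\Co\ne0$ when $g\neq0$, as $\deg g<d$. So $g\mapsto\Psi$ is injective, on a space of dimension $\binom dk$.

(ii) Vortices are local minimizers \cite{Bradlow}, so $\K=\K_0$ by Proposition \ref{alternative}. Let $\Psi\in\K$ be odd, with $\psi(y)\ne0$. Since $\psi(y)$ is not a multiple of $\chi_0$, we have $\gamma(df(p))\psi(y)\neq0$ for $p$ in a nonempty open subset of the link. From $\Xi_\psi=0$ we get $|\psi(x)|\ge c|\gamma(v(x))\psi(y)|$. By Lemma \ref{structure}(i), $|\psi|\ge c$ on a tube of fixed radius around an open subcone of $\Co$, near infinity. Hence $\int_{B_R}|\psi|^2\ge cR^m$, contradicting $\Psi\in\K$.
\end{proof}

\section{Fredholm theory for the model vortex}

In this section $\D$ and $\B$ refer to the vortex of Lemma \ref{model}. For $p\in\Co\setminus\{0\}$, let $\nu_1,\nu_2$ be an oriented orthonormal normal frame. We define the orthogonal projection
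$$\Pi_p:=\tfrac12\big(1+i\gamma(\nu_1)\gamma(\nu_2)\big),$$
which commutes with $\gamma(\xi)$ for $\xi\in T_p\Co$.

\subsection{Estimates on slices}
Let $\D_*$ and $\B_*$ be the objects associated with the standard vortex on $\R^2$, still acting on $\Sp$-valued maps, and let $\Pi:=\frac12(1+i\gamma_1\gamma_2)$. We have
$$\gamma(v)=(1-\Pi)\gamma(v)\Pi,\qquad h+i\gamma(\omega)=2h\Pi,\qquad\int_{\R^2}\B_*^*\B_*=4\pi\Pi .$$

\begin{lemma}\label{gap}
If $\Psi\in H^1(\R^2)$ is orthogonal to $\B_*\Sp$, then $\|\D_*\Psi\|\ge c\|\Psi\|$.
\end{lemma}

\begin{proof}
Since $V\to I$ at infinity, the essential spectrum of $-\D_*^2$ lies in $[1,\infty)$. So it suffices to identify the kernel.

Let $\D_*\Psi=0$. The components $\Pi\psi$ and $(1-\Pi)\lambda$ decouple in \eqref{weitz}, and they are annihilated by $\nabla^*\nabla+|u|^2+h$ and $P$ respectively. Hence they vanish. Subtracting some $\B_*\chi$, we can then assume $\psi(0)=0$, so that $F:=\psi/u$ is bounded near $0$. As $\gamma(v)F=0$, away from $0$ we have $DF=\lambda$ and $\Delta F=|u|^2F$. The singularity is removable and $F\in L^2$, so $F=0$.
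\end{proof}

Given $p\in\Sigma$ and $r,R>0$, use coordinates $(y,z)\in(T_p\Co)^\perp\times T_p\Co$ centered at $Rp$, and let
$$\Omega_{p,R}:=\{|y|<rR,\ |z|<rR\}.$$
Let $\zeta(y)$ be a cut-off equal to $1$ for $|y|\le rR/2$ and supported in $\{|y|<rR\}$.

\begin{lemma}\label{chart}
There exist $r,R_0,C>0$ such that the following holds for $R\ge R_0$. Each $\Psi\in H^1_0(\Omega_{p,R})$ can be written, linearly in $\Psi$, as $\Psi=\zeta\B\chi+\Psi^\perp$, where $\chi=\chi(z)$ belongs to $H^1_0(B^m_{rR},\Pi_p\Sp)$ and
$$\|\chi\|\le C\|\Psi\|,\qquad\|\Psi^\perp\|_{H^1}+\|d\chi\|\le C\|\D\Psi\| .$$
If $\Psi$ is even, then so is $\B\chi$.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities which are small when $r$ is small and then $R$ is large, and the index $j\geq 3$ runs over the $z$-directions. Each slice $\{z=\mathrm{const}\}$ meets $\Co$ at a single point $y(z)$, with $|y(z)|\le rR/4$.

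By Lemmas \ref{structure} and \ref{model}, on any ball of fixed radius around this point the solution is $o(1)$-close to the standard vortex, and $|\B|+|\nabla\B|\le Ce^{-K|y-y(z)|}$. In view of \eqref{lift}, on each slice we have
\begin{equation}\label{slice}
\int\zeta^2\B^*\B\,dy=4\pi\Pi_p+o(1),\qquad\int\big(|\nabla_j\B|^2+|\Gamma_j\B+\B\gamma_j|^2\big)\,dy=o(1).
\end{equation}
We define $\chi(z)$ by requiring that $\Psi^\perp$ be orthogonal to $\zeta\B\Pi_p\Sp$ on every slice. This choice respects the parity and gives $\|\chi\|\le C\|\Psi\|$.

\step{The orthogonal part.}
On a slice, let $q(\Phi):=\int|\nabla_y\Phi|^2+(V\Phi,\Phi)$. Take $\varphi_1^2+\varphi_2^2=1$, where $\varphi_1=1$ on $B_L(y(z))$, $\varphi_1=0$ outside $B_{2L}(y(z))$ and $|d\varphi_i|\le C/L$. Then
$$q(\Psi^\perp)\ge q(\varphi_1\Psi^\perp)+q(\varphi_2\Psi^\perp)-CL^{-2}\|\Psi^\perp\|^2.$$
On the support of $\varphi_2$ we have $V\ge\frac12$. On the support of $\varphi_1$ the form $q$ is $o(1)$-close to $\|\D_*\cdot\|^2$, and $\varphi_1\Psi^\perp$ is almost orthogonal to $\B_*\Sp$ if $L$ is large. Lemma \ref{gap} and the boundedness of $V$ give $q(\Psi^\perp)\ge c\int|\nabla_y\Psi^\perp|^2+|\Psi^\perp|^2$. By \eqref{weitz},
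$$\|\D\Psi^\perp\|\ge c\|\Psi^\perp\|_{H^1}.$$

\step{The tangential part.}
Let $\xi:=\sum_j\gamma_j\de_j\chi$. It takes values in $\Pi_p\Sp$, and $\|\xi\|=\|d\chi\|$. By \eqref{lift} and \eqref{slice},
$$\|\D(\zeta\B\chi)+\zeta\B\xi\|=o(1)\|d\chi\|,\qquad\|\zeta\B\xi\|^2=(4\pi+o(1))\|d\chi\|^2.$$
Here the term containing $d\zeta$ is exponentially small, and is absorbed using $\|\chi\|\le CR\|d\chi\|$.

\step{The mixed term.}
Write $\D=\D_y+\sum_j\Gamma_j\nabla_j$, and fix a slice and a vector $\xi\in\Pi_p\Sp$. Since $\D_y(\B\xi)=-\sum_j\Gamma_j(\nabla_j\B)\xi$, an integration by parts in $y$ gives
$$\int(\D_y\Psi^\perp,\zeta\B\xi)\,dy=o(1)|\xi|\,\|\Psi^\perp\|_{L^2_y}.$$
In the terms $\int(\nabla_j\Psi^\perp,\Gamma_j\zeta\B\xi)\,dy$ we can replace $\Gamma_j\B$ with $-\B\gamma_j$, at the cost of an error $o(1)|\xi|\|\nabla_j\Psi^\perp\|_{L^2_y}$. Differentiating the orthogonality condition gives
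$$\int(\nabla_j\Psi^\perp,\zeta\B\gamma_j\xi)\,dy=-\int(\Psi^\perp,\zeta(\nabla_j\B)\gamma_j\xi)\,dy=o(1)|\xi|\,\|\Psi^\perp\|_{L^2_y}.$$
Integrating in $z$, we find $|(\D\Psi^\perp,\zeta\B\xi)_{L^2}|\le o(1)\|\Psi^\perp\|_{H^1}\|d\chi\|$. The three estimates together prove the lemma.
\end{proof}

We fix a partition of unity $\{\varphi_l\}$ on $\R^n\setminus\{0\}$, invariant under $x\mapsto2x$ and with finitely many members in each dyadic shell. We require that each $\varphi_l$ be supported either in a cylinder $\Omega_{p,R}$ or in a closed cone meeting $\Co$ only at $0$. Let $R_l$ be the distance of its support from the origin. For large $R_l$ we write
\begin{equation}\label{pieces}
\varphi_l\Psi=\zeta_l\B\chi_l+\Psi_l^\perp,\qquad\|\Psi_l^\perp\|_{H^1}+\|d\chi_l\|\le C\|\D(\varphi_l\Psi)\| .
\end{equation}
For members of the first kind this is Lemma \ref{chart}. For the others we take $\chi_l:=0$ and use \eqref{weitz}.

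\subsection{Weighted estimates}
Given an orthonormal tangent frame $\{\tau_j\}$, let $D_\Co:=\sum\gamma(\tau_j)\de_{\tau_j}$, acting on maps $\Co\setminus\{0\}\to\Sp$. Since $\Co$ is minimal, $D_\Co$ is formally skew-adjoint. In polar coordinates,
$$D_\Co=\gamma(x/|x|)\big(\de_{|x|}+|x|^{-1}A\big),$$
where $A$ is a self-adjoint elliptic operator on $\Sigma$.

We fix $\beta\in(0,1)$ such that $\mathfrak d:=\dist(\frac m2-\beta,\operatorname{spec}A)>0$. Write $\eta=|x|^{\beta-m/2}\hat\eta$ and use the variable $\log|x|$. For compactly supported $\eta\in H^1(\Co\setminus\{0\})$ this gives
\begin{equation}\label{cone}
\big\||x|^{1-\beta}D_\Co\eta\big\|\ge\mathfrak d\,\big\||x|^{-\beta}\eta\big\| .
\end{equation}

Set $\|\Psi\|_b:=\|\ang x^{-b}\Psi\|$. Let $X$ be the space of even pairs with $\|\Psi\|_X:=\|\Psi\|_\beta+\|\D\Psi\|_{\beta-1}<\infty$, and let $Y$ be the space of odd pairs with finite norm $\|\cdot\|_{\beta-1}$.

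\begin{proposition}\label{fredholm}
For some ball $B$ and all $\Psi\in X$ we have
\begin{equation}\label{apriori}
\|\Psi\|_X\le C_1\|\D\Psi\|_{\beta-1}+C\|\Psi\|_{L^2(B)} .
\end{equation}
The operator $\D:X\to Y$ is Fredholm, with index at least $\binom dk$.
\end{proposition}

\begin{proof}
\step{Estimate on annuli.}
We claim that, given $L$, for $R$ a large power of $2$ we have
$$\|\D\Psi\|_{\beta-1}\ge\tfrac{\mathfrak d}2\|\Psi\|_\beta\quad\text{whenever $\Psi$ is supported in }\{R\le|x|\le LR\}.$$
Suppose that this fails for some $\Psi_R$, along a sequence $R\to\infty$. Normalize so that $\|\Psi_R\|^2=R^m$; then $\|\D\Psi_R\|^2\le CR^{m-2}$.

In \eqref{pieces}, the terms $\Psi_l^\perp$ have norm $o(R^{m/2})$. The maps $\chi_l(R\,\cdot)$ are bounded in $H^1_0$, so they subconverge in $L^2$. Moreover, by Lemmas \ref{structure} and \ref{model}, the rescalings of $R^{-m}\B^*\B\,dx$ converge to $4\pi\Pi_p\,d\mathcal H^m(p)$ on $\Co$.

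Approximating the limits of the $\chi_l$ by continuous maps, we find a nonzero, compactly supported $\eta=\Pi\eta\in L^2(\Co\setminus\{0\})$ such that
$$R^{-m}\int(\Psi_R,\B\xi(x/R))\to4\pi\int_\Co(\eta,\xi),\qquad R^{2\beta-m}\|\Psi_R\|_\beta^2\to4\pi\big\||x|^{-\beta}\eta\big\|^2,$$
for all continuous $\xi$.

Now take $\xi\in C_c^\infty(\R^n\setminus\{0\},\Sp)$ with vanishing normal derivatives along $\Co$. By \eqref{lift},
$$R\,\D(\B\xi(x/R))=-\B\,(D\xi)(x/R)+o(R^{m/2})\quad\text{in }L^2,$$
and $D\xi=D_\Co\xi$ on $\Co$. Hence
$$R^{1-m}\int(\D\Psi_R,\B\xi(x/R))\to4\pi\int_\Co(\eta,D_\Co\xi).$$
By Cauchy--Schwarz, $D_\Co\eta\in L^2$ and $\||x|^{1-\beta}D_\Co\eta\|\le\frac{\mathfrak d}2\||x|^{-\beta}\eta\|$. This contradicts \eqref{cone}.

\step{Conclusion.}
Take radial functions $\vartheta_i$ with $\sum\vartheta_i^2=1$, supported in annuli of ratio $L$, such that $\sum|d\vartheta_i|^2\le C(|x|\log L)^{-2}$. Apply the claim to $\vartheta_i\Psi$ on all annuli far enough from the origin, and sum. For $L$ large the error terms are absorbed, and we obtain \eqref{apriori}.

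The restriction map $X\to L^2(B)$ is compact by ellipticity, so $\D$ has finite-dimensional kernel and closed range. The annihilator of the range consists of odd solutions of $\D\Psi=0$ with $\|\Psi\|_{1-\beta}<\infty$. These belong to $\K$, so they vanish by Lemma \ref{modes}(ii). The kernel contains the solutions of Lemma \ref{modes}(i), since $\beta>0$.
\end{proof}

\section{Proof of the index bound}\label{s:transplant}

Let $(u,\nabla)$ be asymptotic to $\Co=\{f=0\}$. After a conjugation, the orientation in Lemma \ref{structure} is the complex one. Objects associated with the model vortex now carry the subscript $0$.

The difference $\D-\D_0$ is not small as a map $X\to Y$, because $X$ does not control $\|\Psi\|_{\beta-1}$. We fix this by replacing $\B_0$ with $\B$ in the decomposition \eqref{pieces}.

\begin{proposition}\label{transplant}
For the solution $(u,\nabla)$ we have $\dim\K\ge\binom dk$.
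\end{proposition}

\begin{proof}
Let $\theta>0$ be small. Constants $C$ do not depend on $\theta$.

\step{Aligning the two solutions.}
Extend the field $s$ of Lemma \ref{structure} to a conical neighborhood of $\Co$, using the nearest point projection. Cut it off with a $0$-homogeneous function, and also inside a large ball. Then $\Theta(x):=x+s(x)$ is a diffeomorphism of $\R^n$ with $|d\Theta-I|\le\theta$, and $d\Theta\to I$ at infinity. The pullback $(\tilde u,d-i\tilde\alpha)$ of $(u,\nabla)$ vanishes, near infinity, exactly on $\Co$.

We claim that, in a suitable gauge,
$$|\tilde u-u_0|+|\tilde\alpha-\alpha_0|\to0\quad\text{at infinity}.$$
On $\{\varrho\ge1\}$ choose the gauge where $\tilde u/u_0>0$. There, $\tilde\alpha-\alpha_0$ is the difference of the gauge-invariant forms $-\im(\bar uv)/|u|^2$ of the two pairs. So the claim holds on this set, by Lemma \ref{structure}(i) and exponential decay.

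On balls of radius $10$ centered on $\Co$, Lemma \ref{structure}(i) provides gauges in which the claim holds. On the overlaps, all these gauges differ by maps tending to $1$ in $C^1$. A partition of unity glues them into one gauge outside a ball. This gauge extends to $\R^n$, because the complement of a ball is simply connected.

Let $\tilde\D$ and $\tilde\B$ be $\D$ and $\B$, transported by $\Theta$ and by this gauge, without rotating the spinors. The principal part of $\tilde\D$ has coefficients $\tilde\Gamma_j=\Gamma_j+O(\theta)$, and $\tilde\D(\tilde\B\chi)=\sum\tilde\Gamma_j\tilde\B\de_j\chi$. Outside a large ball $B_\rho$ we have
\begin{equation}\label{close}
|(\tilde\D-\D_0)\Psi|\le C\theta(|\nabla_0\Psi|+|\Psi|),\qquad|\tilde\B-\B_0|\le\theta e^{-K\varrho},
\end{equation}
for some $K>0$. Inside $B_\rho$, the first bound holds with an additional term $C_\theta|\Psi|$.

\step{Comparing the indices.}
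Let the sums below run over the indices with $R_l\ge2\rho$, and set $\varphi_*:=1-\sum\varphi_l$. Given $\Psi\in X$, decompose it as in \eqref{pieces} for the model vortex, and let
$$\mathcal T\Psi:=\Psi+\sum\zeta_l(\tilde\B-\B_0)\chi_l .$$
This pair is even, and $\|\mathcal T\Psi-\Psi\|_\beta\le C\theta\|\Psi\|_\beta$. So $\mathcal T$ is injective.

The operator $\mathcal E:=\tilde\D\mathcal T-\D_0$ is given by
$$\mathcal E\Psi=(\tilde\D-\D_0)\Big(\varphi_*\Psi+\sum\Psi_l^\perp\Big)+\sum_{l}\sum_j(\tilde\Gamma_j\tilde\B-\Gamma_j\B_0)\,\de_j(\zeta_l\chi_l).$$
By \eqref{pieces}, \eqref{close} and $\|\chi_l\|\le CR_l\|d\chi_l\|$, the terms with index $l$ have norm at most $C\theta\|\D_0(\varphi_l\Psi)\|$. Moreover,
$$\sum R_l^{2-2\beta}\|\D_0(\varphi_l\Psi)\|^2\le C\|\Psi\|_X^2 .$$
Estimating the term $\varphi_*\Psi$ with \eqref{weitz}, we obtain, for some ball $B'$,
$$\|\mathcal E\Psi\|_{\beta-1}\le C\theta\|\Psi\|_X+C_\theta\|\Psi\|_{L^2(B')} .$$

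Choose $\theta$ so that $C_1C\theta\le\frac12$. Then every operator $\D_0+t\mathcal E$, with $0\le t\le1$, satisfies an estimate of the form \eqref{apriori}, and is therefore semi-Fredholm. The index is constant along this path, so the kernel of $\tilde\D\mathcal T$ has dimension at least $\binom dk$. Applying $\mathcal T$ and transporting back, we get as many independent solutions of $\D\Psi=0$ with $\|\Psi\|_\beta<\infty$. They belong to $\K$, since $\beta<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
Suppose that the Morse index is less than $2^{-k}\binom dk$. By Propositions \ref{alternative} and \ref{transplant} we have $\K_0\neq0$, so the vectors $v(x)$ span an isotropic subspace of $\C^n$. By Lemma \ref{structure}(i), this subspace contains $df(p)$ for all $p\in\Co$, hence all $(1,0)$-covectors. These form a maximal isotropic subspace. Thus $\nabla^{0,1}u=0$, and \eqref{vortex} follows from \eqref{repr}.

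In a holomorphic trivialization, $u$ is an entire function. Choose coordinates $(z_1,z')$ with $f(1,0)\neq0$. By Lemma \ref{structure}, the zeros satisfy $|z_1|\le C(1+|z'|)$. By Liouville's theorem, the elementary symmetric functions of the roots in $z_1$ are polynomials in $z'$. So the divisor of $u$ is that of a polynomial. It blows down to $\Co$ with multiplicity one, and hence the top-degree part of this polynomial is a multiple of $f$.
\end{proof}

\section{Uniqueness of the blow-down}

We now let $n\ge4$, and $\Co$ is any regular cone. Let $J_{jl}:=2\im(\bar v_jv_l)+2h\omega_{jl}$ be the Jacobian. For an oriented $m$-plane $S$, with oriented normal frame $e_1,e_2$, the excess density is
$$e-J_{12}=\sum_{j\ge3}|v_j|^2+\big(|\omega|^2-\omega_{12}^2\big)+|v_1+iv_2|^2+(h-\omega_{12})^2 .$$
Denoting by $P_S$ the projection on $S$, a direct comparison of the entries gives
\begin{equation}\label{stress}
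|T-eP_S|\le C\sqrt{e\,(e-J_{12})} .
\end{equation}
Let $\E(x,s)$ be the minimum over $S$ of $s^{-m}\int_{B_s(x)}(e-J_{12})$. We use the following results.

\begin{thm}[\cite{DHP}]\label{dhp}
There exist $\tau,R_0,C>0$ with the following property. Let $(u,\nabla)$ be an entire local minimizer satisfying \eqref{growth}, and suppose that $x\in Z$, $R\ge R_0$ and $\int_{B_R(x)}e\le(2\pi+\tau)|B_R^m|$.
\begin{enumerate}
\item[(i)] The set $Z\cap B_{R/2}(x)$ lies within distance $CR^{1/3}$ of a graph over an $m$-plane whose $C^{1,1/2}$ norm, after rescaling by $1/R$, is at most $1$. Each normal slice through $B_{R/4}(x)$ contains a zero of $u$.
\item[(ii)] If $u(x)=0$, then $\E(x,s)\le C\big(\frac sR\E(x,R)+\frac1s\big)$ for $1\le s\le R$.
\item[(iii)] If the energy bound holds for all large $R$, then the solution is a standard vortex, up to rigid motions, gauge and conjugation.
\end{enumerate}
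\end{thm}

Part (i) is \cite[Theorem 1.7 and Section 9]{DHP}, and part (iii) is \cite[Theorem 1.9]{DHP}. For part (ii), \cite[Theorem 1.10]{DHP} gives a fixed $\rho\in(0,1)$ such that, for large $s$, either $\E(x,\rho s)\le\rho\E(x,s)$ or $\E(x,s)\le1/s$. The bound follows by iteration.

\begin{proof}[Proof of Theorem \ref{unique}]
Fix a metric for the weak convergence of measures, and a small $\theta>0$. We call a radius $R$ \emph{good} if $\mu_R$ is within distance $\theta$ of $\Co$. All blow-downs are stationary cones with the same density. By Allard's theorem \cite{Allard}, those within distance $\theta$ of $\Co$ are regular cones of multiplicity one, with links smoothly close to $\Sigma$.

\step{Step 1: an almost minimal graph.}
Let $R$ be good and large. Theorem \ref{dhp} applies on balls of radius $r_0R$ centered at points of $Z$ with $R/20\le|x|\le20R$, for a small fixed $r_0$. We glue the resulting graphs with a partition of unity. This gives a normal graph $M$ over $\Co\cap\{R/10<|x|<10R\}$, at Hausdorff distance at most $CR^{1/3}$ from $Z$ in this region. After rescaling, its defining function is bounded in $C^{1,1/2}$ and small in $C^0$, hence small in $C^{1,1/4}$.

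Let $s:=R^{1/2}$, and let $x$ be a zero of $u$ in this region. We have $\E(x,s)\le CR^{-1/2}$; let $S$ be an optimal plane. By \eqref{stress},
$$\int_{B_s(x)}|T-eP_S|\le CR^{-1/4}s^m .$$
In $B_s(x)$, both $Z$ and $M$ lie within distance $CR^{1/3}=CR^{-1/6}s$ of $x+S'$, where $S'$ is a tangent plane of $M$ near $x$. Test $\operatorname{div}T=0$ with a cut-off times $P_{S'}^\perp(\cdot-x)$. Using exponential decay, we get $|P_S-P_{S'}|^2\le CR^{-1/6}$.

It follows that $T=J_{12}P_{S'}$ up to an error of size $CR^{-1/12}s^m$ in $L^1(B_s(x))$, where $J_{12}$ now refers to $S'$. On the slices orthogonal to $S'$, the integral of $J_{12}$ is $2\pi$ times the degree of $u$, up to an exponentially small error. The degree is $1$, by the upper and lower energy bounds. Hence
$$\Big|\int\varphi\,T-2\pi\int_M\varphi\,P_{TM}\Big|\le CR^{-1/12}s^m$$
for all $\varphi$ supported in $B_{s/2}(x)$ with $|\varphi|+s|d\varphi|\le1$.

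We sum over a partition of unity and use $\operatorname{div}T=0$ again. The rescaled graph $M':=M/R$ then satisfies
\begin{equation}\label{weakmin}
\Big|\int_{M'}\operatorname{div}_{M'}\xi\Big|\le CR^{-1/12}\|\xi\|_{C^2}
\end{equation}
for all vector fields $\xi$ compactly supported in the annulus.

\step{Step 2: an exactly minimal graph.}
Fix $L\in[8,9]$ such that the Jacobi operator of $\Co\cap\{1/L<|x|<L\}$ has trivial Dirichlet kernel. The minimal surface operator, in divergence form, maps $C^{1,a}$ to the space $C^{-1,a}$ of distributions $\operatorname{div}F+g$ with $F,g\in C^{0,a}$.

On $M'$ it is bounded in $C^{-1,1/2}$ and satisfies \eqref{weakmin}. By interpolation it is $O(R^{-\delta})$ in $C^{-1,1/4}$, for some $\delta>0$. The inverse function theorem then gives a minimal graph with the same boundary values, at distance $O(R^{-\delta})$ from $M'$ in $C^{1,1/4}$. In the interior it is smoothly close to $\Co$.

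\step{Step 3: the \L ojasiewicz--Simon argument.}
Suppose that the radii $R_j=2^jR_*$ are good for $0\le j\le N$, with $R_*$ large. Let $M_j$ be the minimal graph at scale $R_j$, and let $t_j:=\log R_j$. Write the rescaled slice $e^{-t}M_j\cap S^{n-1}$ as a normal graph $w_j(t)$ over $\Sigma$.

Consecutive graphs are both close to $Z$. So, after decreasing $\delta$, they differ by at most $\epsilon_j:=CR_j^{-\delta}$ in $C^1$ near $t=t_{j+1}$. Set
$$d_j:=\|\de_tw_j\|_{L^2(\Sigma\times[t_j,t_{j+1}])},\qquad b_j(t):=e^{-mt}\int_{M_j\cap\de B_{e^t}}|x^T|-|\Sigma| .$$
By the monotonicity formula, $b_j$ is increasing and its increment on $[t_j,t_{j+1}]$ is comparable to $d_j^2$.

The function $\de_tw_j$ solves a linear elliptic system, so its $C^1$ norm near the midpoint of $[t_j,t_{j+1}]$ is at most $Cd_j$. The corresponding slice $\Sigma'$ therefore has mean curvature $O(d_j)$ in the sphere, and there $b_j=|\Sigma'|-|\Sigma|+O(d_j^2)$. By \cite[Theorem 3]{Simon}, there is $\vartheta\in(0,\frac12]$ such that
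$$\big||\Sigma'|-|\Sigma|\big|^{1-\vartheta}\le C\|H_{\Sigma'}\|\le Cd_j.$$

Let $D_j:=d_j+\epsilon_j^{1/2}$ and $B_j:=b_j(t_j)-C'\sum_{l\ge j}\epsilon_l$, with $C'$ large. For $j<N$ we obtain
$$B_{j+1}-B_j\ge cD_j^2,\qquad\max\{|B_j|,|B_{j+1}|\}^{1-\vartheta}\le CD_j .$$
Hence $\operatorname{sgn}(B_j)|B_j|^\vartheta$ increases by at least $cD_j$ at each step, and
$$\|w_N(t_N)-w_0(t_0)\|_{L^2(\Sigma)}\le C\sum_{j<N}D_j\le C\max_j|B_j|^\vartheta .$$
The right-hand side tends to $0$ as $R_*\to\infty$, uniformly in $N$, because all blow-downs have the same density.

Now let $R_*\to\infty$ along radii where $\mu_{R_*}\to\Co$. If $\Co$ is not the only blow-down and $\theta$ is small enough, there is a first radius $R'>R_*$ at which $\mu_{R'}$ has distance exactly $\theta$ from $\Co$. Apply the previous bound with $R_N\le R'<2R_N$. It shows that the limit of $\mu_{R'}$ is a cone with link $\Sigma$, which is a contradiction. So $\Co$ is the only blow-down.

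\step{Step 4: tangential derivatives.}
Let $x_j$ and $p$ be as in Definition \ref{asym}. By exponential decay, we can assume that $x_j$ is at bounded distance from $Z$. By monotonicity, a limit of the translates is a nontrivial minimizer with density at most $2\pi$. By Theorem \ref{dhp}(iii) it is a standard vortex, invariant along some plane $S_\infty$. In particular, we can move $x_j$ by a bounded amount and assume $u(x_j)=0$.

By \eqref{stress}, the optimal planes at two comparable scales $s,s'$ differ by at most $C\sqrt{\E(x_j,s)+\E(x_j,s')}$. Summing over dyadic scales with Theorem \ref{dhp}(ii), the optimal planes at scales $s$ and $r|x_j|$ differ by at most
$$C\big(\E(x_j,r|x_j|)^{1/2}+s^{-1/2}\big).$$
Let $j\to\infty$ and then $r\to0$. The excess $\E(x_j,r|x_j|)$ tends to zero by \cite[Proposition 5.3]{DHP}, and the optimal plane at this scale tends to $T_p\Co$. Letting finally $s\to\infty$, we conclude that $S_\infty=T_p\Co$.
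\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{unique}, the minimizer is asymptotic to $\{f=0\}$. Its Morse index is $0<2^{-k}\binom dk$, so Theorem \ref{index} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Allard} W.~K.~Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{Badran} M.~Badran, \emph{Stable solutions in the abelian Higgs model}, arXiv:2609.11647.
\bibitem{BGH} M.~Badran, M.~A.~M.~Guaraco, A.~Halavati, \emph{Integral curvature estimates and geodesic limits for stable abelian Higgs fields}, arXiv:2609.21893.
\bibitem{Bradlow} S.~B.~Bradlow, \emph{Vortices in holomorphic line bundles over closed K\"ahler manifolds}, Comm. Math. Phys. 135 (1990).
\bibitem{DHP} G.~De Philippis, A.~Halavati, A.~Pigati, \emph{Decay of excess for the abelian Higgs model}, arXiv:2405.13953.
\bibitem{EFM} N.~Edelen, L.~A.~Franco Reyna, P.~Minter, \emph{Entire area-minimizing surfaces in $\R^4$ are algebraic}, arXiv:2602.02997.
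\bibitem{JR} R.~Jackiw, P.~Rossi, \emph{Zero modes of the vortex-fermion system}, Nuclear Phys. B 190 (1981).
\bibitem{JT} A.~Jaffe, C.~H.~Taubes, \emph{Vortices and monopoles}, Birkh\"auser, 1980.
\bibitem{LO} Y.~Li, G.~Orriols, \emph{Abelian Higgs vortices near a minimal surface with multiplicity}, arXiv:2612.13682.
\bibitem{LM} R.~B.~Lockhart, R.~C.~McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{Micallef} M.~J.~Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984).
\bibitem{MW} M.~J.~Micallef, J.~G.~Wolfson, \emph{The second variation of area of minimal surfaces in four-manifolds}, Math. Ann. 295 (1993).
\bibitem{NW} H.~T.~Nguyen, S.~Wang, \emph{Allard regularity for abelian Yang--Mills--Higgs equation}, arXiv:2604.19542.
\bibitem{PS} A.~Pigati, D.~Stern, \emph{Minimal submanifolds from the abelian Higgs model}, Invent. Math. 223 (2021).
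\bibitem{Savin} O.~Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).
\bibitem{Simon} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{Taubes} C.~H.~Taubes, \emph{Arbitrary $N$-vortex solutions to the first order Ginzburg--Landau equations}, Comm. Math. Phys. 72 (1980).
\end{thebibliography}
\end{document}
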